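\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[a4paper,textwidth=158mm,textheight=238mm,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ke}{ds^2_{\mathrm{KE}}}
\newcommand{\quot}{\backslash}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frm}{\mathfrak m}
\newcommand{\frp}{\mathfrak p}
\newcommand{\frt}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
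\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rigidity of convex domains]{A short proof of the rigidity of convex domains with finite-volume quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Kuai, Liu and Wu that a bounded convex domain with a quotient of finite K\"ahler--Einstein volume is symmetric. The main step is a vanishing theorem for tensors built from complete holomorphic vector fields, which follows from the symmetry of the heat kernel. Applied to two tensors, it shows that the automorphism group is semisimple and that its orbits are complex submanifolds. As a consequence, every bounded pseudoconvex domain with a finite-volume quotient is the product of a bounded symmetric domain and a complex manifold with discrete automorphism group. Kuai, Liu and Wu obtained this splitting for contractible domains with the uniform squeezing property; neither hypothesis is needed here. The discrete groups may have torsion, and no boundary regularity is assumed.
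\end{abstract}
\maketitle

\section{Introduction}

Frankel~\cite{Fra89} showed in 1989 that, up to biholomorphism, the only bounded convex domains covering compact complex manifolds are the bounded symmetric domains. Whether compactness could be weakened to finite volume was a long-standing question; see~\cite{Siu91}. Zimmer~\cite{Zim21} answered it for boundaries of class $C^{1,\alpha}$, and Pu--Wang~\cite{PW26a,PW26b} treated piecewise smooth boundaries. The general case is a recent theorem of Kuai, Liu and Wu~\cite[Theorem~1]{KLW26}. The purpose of this paper is to give a simpler proof of it.

\begin{mainthm}[Kuai--Liu--Wu]\label{thm:convex}
Let $U\subset\C^n$ be a bounded convex domain. If $U$ has a finite-volume quotient, then $U$ is biholomorphic to a bounded symmetric domain.
\end{mainthm}

The conventions are those of~\cite{KLW26}. Every bounded pseudoconvex domain $U$ carries a unique complete K\"ahler metric $\ke$ with $\Ric(\ke)=-\ke$ \cite{CY80,MY83}. We say that $U$ has a \emph{finite-volume quotient} if, for some discrete subgroup $\Gamma<\Aut(U)$, the orbifold $\Gamma\quot U$ has finite volume in this metric. The group $\Gamma$ need not act freely.

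Theorem~\ref{thm:convex} is closely tied to a conjecture of Kazhdan, according to which an irreducible bounded domain with a compact quotient is symmetric unless its automorphism group is discrete. This was proved by Nadel~\cite{Nad90} and Frankel~\cite{Fra95}. Most of the work in~\cite{KLW26} goes into a finite-volume version for contractible domains that are holomorphic homogeneous regular, or uniformly squeezing (HHR/USq). Our argument proves that version without these two hypotheses.

\begin{mainthm}\label{thm:split}
Let $U\subset\C^n$ be a bounded pseudoconvex domain with a finite-volume quotient. Then there is a biholomorphism
\[
                         U\cong S\times Y,
\]
where $S$ is a bounded symmetric domain and $Y$ is a connected complex manifold such that $\Aut(Y)$ is discrete. Either factor may be a point.
\end{mainthm}

HHR/USq domains are pseudoconvex~\cite[Theorem~1]{Yeu09}, and $Y$ is contractible whenever $U$ is. Hence Theorem~\ref{thm:split} contains \cite[Theorem~2]{KLW26}. For irreducible $U$ it is Kazhdan's conjecture with compactness replaced by finite K\"ahler--Einstein volume.

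\subsection*{Methods}
We keep the plan of~\cite{KLW26}, which goes back to~\cite{Fra89}: split off the symmetric factor, and show that a remaining convex factor would carry a flow. The proof of the splitting is different. Let $G=\Aut_0(U)$, with Lie algebra $\frg$. A tensor $\tau\in\frg^{\otimes k}$ defines a holomorphic tensor field on $U$, and we prove that this field vanishes if $\Gamma$ preserves the line $\R\tau$. Otherwise its length would increase, with probability close to one, along a long Brownian path. On a quotient of finite volume, time reversal bounds this probability by one half. The proof is written with the resolvent of the Laplacian and needs no probability theory.

We use the vanishing twice. The top exterior power of an abelian ideal shows that $\frg$ is semisimple. The Casimir tensor shows, by linear algebra, that every $G$-orbit is complex. A classical argument of Borel~\cite{Bor54} then makes every stabilizer a maximal compact subgroup, and the product decomposition follows. This replaces the use in~\cite{KLW26} of $L^2$-Betti numbers, bounded geometry, Prasad's rank formula, Borel density, auxiliary uniform lattices, tube estimates, Smith theory and torus localization.

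For Theorem~\ref{thm:convex} we need, as in~\cite{KLW26}, an orbit accumulation point whose normal cone has totally real span. We obtain it by deforming a Gaussian integral. The same computation shows that an exposed face through the point is totally real, so that exponentials of quadratic polynomials suffice to place the point in an orbit closure. Neither Bedford--Taylor theory nor an existence theorem for peak functions is required. The last two steps are not new: the rescaled translations are those of~\cite[Section~7]{KLW26}, and the convexity of the factor is due to Frankel~\cite{Fra89}. We include short proofs of both. No result of~\cite{KLW26} is assumed.

Several ingredients have well-known sources. For invariant tensor fields and compact quotients, the vanishing is a consequence of Bochner's method~\cite{Kob80}. Testing an abelian ideal against the negativity of the tangent bundle is an idea from the compact case~\cite{Fra89,Nad90}. The time reversal is an instance of the mass-transport principle~\cite{BLPS99}, the averaging over $G$ is G\aa rding's smoothing~\cite{Gar47}, and the form in the Gaussian integral is the one behind the weighted integral formulas of Berndtsson--Andersson~\cite{BA82}.

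\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects two lemmas on bounded holomorphic maps. Section~\ref{sec:structure} proves the vanishing theorem and its two consequences, and Section~\ref{sec:splitting} completes the proof of Theorem~\ref{thm:split}. Convexity enters in Section~\ref{sec:boundary}, where the boundary point is found. Theorem~\ref{thm:convex} is proved in Section~\ref{sec:flows}.

\section{Notation and preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:splitting}, $U\subset\C^n$ is a bounded pseudoconvex domain and $\Gamma<\Aut(U)$ is a discrete subgroup with $\Vol(\Gamma\quot U)<\infty$. Integrals over $U$ and the Laplacian $\Delta=\operatorname{div}\nabla$ refer to $\ke$, which is $\Aut(U)$-invariant by uniqueness. Euclidean norms are written $|\cdot|$.

By H.~Cartan's theorem, $\Aut(U)$ is a Lie group whose action on $U$ is smooth and proper~\cite[Chapter~5]{Kob98}. Let $G$ be its identity component and $\frg$ its Lie algebra. Each $X\in\frg$ is determined by the holomorphic vector field
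\[
       X(z)=\frac{d}{ds}\Big|_{s=0}\exp(sX)z\in\C^n,
\]
and
\begin{equation}\label{eq:ad}
       (\Ad(\gamma)X)(\gamma z)=d\gamma_z(X(z))\qquad(\gamma\in\Aut(U)).
\end{equation}
The stabilizer $G_z$ is compact, with Lie algebra $\{X:X(z)=0\}$.

\subsection{The resolvent and quotient volume}

Let $p_t(x,y)$ be the heat kernel of $U$. It is positive, symmetric and invariant under isometries, and it is the increasing limit of the Dirichlet heat kernels of any smooth exhaustion~\cite{Gri09}. On a complete manifold with Ricci curvature bounded below, $p_t(x,\cdot)$ has integral one~\cite{Yau78}. For $\lambda>0$ put
\[
  r_\lambda(x,y)=\lambda\int_0^\infty e^{-\lambda t}p_t(x,y)\,dt,
  \qquad
  R_\lambda u(x)=\int_U r_\lambda(x,y)u(y)\,dy.
\]
Thus $r_\lambda$ is the kernel of $\lambda(\lambda-\Delta)^{-1}$. It is positive, symmetric and invariant, and $R_\lambda1=1$.

The countable group $\Gamma$ acts properly, and it acts freely outside a countable union of proper analytic subsets. Hence there is a Borel set $\cD\subset U$ whose $\Gamma$-translates are disjoint and cover $U$ up to a null set. Its volume is $\Vol(\Gamma\quot U)\in(0,\infty)$. If $\psi\ge0$ is a Borel function on $U\times U$ with $\psi(\gamma x,\gamma y)=\psi(x,y)$ for all $\gamma\in\Gamma$, then
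\begin{equation}\label{eq:reversal}
  \int_{\cD\times U}\psi(x,y)\,r_\lambda(x,y)\,dx\,dy
   =\int_{\cD\times U}\psi(y,x)\,r_\lambda(x,y)\,dx\,dy.
\end{equation}
Indeed, $\psi r_\lambda$ has the same integral over $\cD\times\gamma\cD$ as over $\gamma^{-1}\cD\times\cD$. Sum over $\gamma$ and interchange $x$ and $y$.

\subsection{Bounded holomorphic maps}

For a holomorphic map $f:U\to\C^N$, let $\|df\|$ be the Hilbert--Schmidt norm of its real differential, from $\ke$ to the Euclidean metric.

\begin{lemma}\label{lem:energy}
If $f:U\to\C^N$ is bounded and holomorphic, then
\[
       |f|^2\le R_\lambda|f|^2,
       \qquad
       R_\lambda\|df\|^2\le\lambda\sup_U|f|^2.
\]
\end{lemma}

\begin{proof}
Put $u=|f|^2$. Holomorphic functions on a K\"ahler manifold are harmonic, so $\Delta u=2\|df\|^2\ge0$. Both inequalities therefore follow from
\begin{equation}\label{eq:resolvent}
                    R_\lambda(\Delta u)=\lambda(R_\lambda u-u).
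\end{equation}
To check this identity, exhaust $U$ by smooth domains $U_j\Subset U$, and let $R^j$ be the operator $\lambda(\lambda-\Delta)^{-1}$ on $U_j$ with Dirichlet boundary condition. The functions
\[
       v_j=u-R^ju+\lambda^{-1}R^j(\Delta u)\qquad\text{and}\qquad 1-R^j1
\]
solve $\Delta v=\lambda v$, with boundary values $u$ and $1$. By the maximum principle, $|v_j|\le(1-R^j1)\sup u$. The kernels of $R^j$ increase to $r_\lambda$, and $R_\lambda1=1$. Hence $v_j\to0$ pointwise, and monotone convergence gives~\eqref{eq:resolvent}.
\end{proof}

The next lemma says that a single orbit detects the supremum norm. The envelope in its proof is the one used in~\cite[Lemma~6.3]{KLW26}.

\begin{lemma}\label{lem:orbit}
If $f:U\to\C^N$ is bounded and holomorphic, then
\[
            \sup_{\gamma\in\Gamma}|f(\gamma x)|=\sup_U|f|
            \qquad\text{for every }x\in U.
\]
\end{lemma}

\begin{proof}
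The function $w=\sup_\gamma|f\circ\gamma|^2$ is bounded and $\Gamma$-invariant, and it is continuous by Cauchy's estimates. Lemma~\ref{lem:energy}, applied to each $f\circ\gamma$, gives $w\le R_1w$. Using~\eqref{eq:reversal} for $\psi(x,y)=w(y)^2$, we find
\[
   \int_{\cD\times U}\bigl(w(x)-w(y)\bigr)^2r_1(x,y)\,dx\,dy
       =2\int_{\cD}w\,(w-R_1w)\le0.
\]
All terms are finite because $\Vol(\cD)<\infty$. Thus $w$ is constant, and its value is $\sup_Uw=\sup_U|f|^2$.
\end{proof}

\section{Semisimplicity and complex orbits}\label{sec:structure}

\subsection{A vanishing theorem}

Let $k\ge1$. To a tensor $\tau=\sum X_{i_1}\otimes\dots\otimes X_{i_k}$ in the real tensor power $\frg^{\otimes k}$ we attach the holomorphic tensor field
\[
   \tau(z)=\sum X_{i_1}(z)\otimes\dots\otimes X_{i_k}(z)\in(\C^n)^{\otimes k},
\]
in which the tensor products are taken over $\C$.

\begin{theorem}\label{thm:vanishing}
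Let $\tau\in\frg^{\otimes k}$, $k\ge1$, and suppose that $\Ad(\gamma)\tau\in\R\tau$ for every $\gamma\in\Gamma$. Then $\tau(z)=0$ for every $z\in U$.
\end{theorem}

\begin{proof}
Suppose that $\tau(z_0)\ne0$. Let $\rho(z)$ be the Hermitian norm of $\tau(z)$ defined by $\ke$. By~\eqref{eq:ad}, each $\rho\circ\gamma$ with $\gamma\in\Gamma$ is a positive constant multiple of $\rho$. The condition $\rho(y)>\rho(x)$ is therefore preserved by the diagonal action of $\Gamma$, and
\[
      \pi_\lambda(x)=\int_{\{y:\,\rho(y)>\rho(x)\}}r_\lambda(x,y)\,dy\in[0,1]
\]
is a $\Gamma$-invariant function. By~\eqref{eq:reversal}, its integral over $\cD$ is unchanged if $\rho(y)>\rho(x)$ is replaced by $\rho(y)<\rho(x)$. These two conditions exclude each other, so
\begin{equation}\label{eq:half}
                  \int_{\cD}\pi_\lambda\le\tfrac12\Vol(\cD).
\end{equation}
We will show that $\pi_\lambda\to1$ pointwise as $\lambda\to0$. Since $0<\Vol(\cD)<\infty$, this contradicts~\eqref{eq:half} by dominated convergence.

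\smallskip
\underline{A bounded image of the tensor field.}
Let $dg$ be a right Haar measure on $G$. Choose $\chi\in C_c^\infty(G)$ with $\chi\ge0$ and $\int\chi\,dg=1$, and put
\[
                    f(z)=\int_G\chi(g)\,g(z)\,dg\in\C^n.
\]
This map is holomorphic, and it is bounded because $U$ is. We take the support of $\chi$ so close to the identity that $df_{z_0}$ is invertible. For $X\in\frg$, right invariance gives
\[
    df_z(X(z))=\int_G\frac{d}{ds}\Big|_{s=0}\chi\bigl(g\exp(-sX)\bigr)\,g(z)\,dg,
\]
which is again bounded on $U$. Consequently
\[
                        F(z)=(df_z)^{\otimes k}\,\tau(z)
\]
is a bounded holomorphic map, with $F(z_0)\ne0$. Multiplying $\tau$ by a positive constant does not change $\pi_\lambda$, so we may assume that $\sup_U|F|=1$. Since $|F|\le\rho\,\|df\|^k$, we then have
\begin{equation}\label{eq:pointwise}
                 |F|^2\le|F|^{2/k}\le\rho^{2/k}\|df\|^2.
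\end{equation}

\smallskip
\underline{The limit of $\pi_\lambda$.}
Fix $x\in U$. In the integral $R_\lambda|F|^2(x)$, use $|F|\le1$ on the set $\{\rho>\rho(x)\}$ and~\eqref{eq:pointwise} on its complement. The two inequalities of Lemma~\ref{lem:energy} give
\[
   |F(x)|^2\le R_\lambda|F|^2(x)
      \le\pi_\lambda(x)+\lambda\,\rho(x)^{2/k}\sup_U|f|^2.
\]
Hence $\liminf_{\lambda\to0}\pi_\lambda(x)\ge|F(x)|^2$ for every $x$. The left-hand side is $\Gamma$-invariant, so Lemma~\ref{lem:orbit} yields
\[
    \liminf_{\lambda\to0}\pi_\lambda(x)\ge\sup_{\gamma\in\Gamma}|F(\gamma x)|^2=1.\qedhere
\]
\end{proof}

\subsection{The radical}

The first application is to an alternating tensor.

\begin{proposition}\label{prop:semisimple}
The Lie algebra $\frg$ is semisimple (possibly zero).
\end{proposition}

\begin{proof}
Otherwise, let $\fra$ be the last nonzero term in the derived series of the radical. It is abelian and is preserved by every automorphism of $\frg$. If $X_1,\dots,X_k$ is a basis of $\fra$, then $\Ad(\Gamma)$ preserves the line spanned by $X_1\wedge\dots\wedge X_k\in\frg^{\otimes k}$. By Theorem~\ref{thm:vanishing}, the vectors $X_1(z),\dots,X_k(z)$ are linearly dependent over $\C$ at every point. Let $l<k$ be their maximal complex rank. After reordering, there is a ball in $U$ on which $X_1(z),\dots,X_l(z)$ are independent over $\C$ and
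\[
                       X_k(z)=\sum_{j\le l}a_j(z)X_j(z)
\]
with holomorphic coefficients $a_j$.

Fix $z$ in this ball, and consider the two elements
\[
       X=\sum_{j\le l}\im a_j(z)\,X_j,
       \qquad
       X'=X_k-\sum_{j\le l}\re a_j(z)\,X_j
\]
of $\fra$. They commute, and $X'(z)=iX(z)$. The partial derivatives of the map
\[
                 \C\longrightarrow U,\qquad s+it\longmapsto\exp(sX+tX')z,
\]
are the images of $X(z)$ and $X'(z)$ under the complex-linear differential of $\exp(sX+tX')$. This map is therefore holomorphic, and it is constant by Liouville's theorem. Thus $X(z)=0$, which means that every $a_j(z)$ is real.

Real-valued holomorphic functions on a ball are constant. By the identity theorem, $X_k$ is a real linear combination of $X_1,\dots,X_l$, a contradiction.
\end{proof}

\subsection{The Casimir tensor}

Let $B$ be the Killing form of $\frg$, which is now known to be nondegenerate. For $z\in U$, let $\frk_z$ be the Lie algebra of $G_z$ and $\frp_z$ its $B$-orthogonal complement. Since $G_z$ is compact and $\ad$ is faithful, $B$ is negative definite on $\frk_z$. Hence $\frg=\frk_z\oplus\frp_z$, and $X\mapsto X(z)$ identifies $\frp_z$ with the tangent space $T_z(Gz)$ of the orbit.

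\begin{proposition}\label{prop:complex}
Every $G$-orbit is a complex submanifold of $U$.
\end{proposition}

\begin{proof}
The orbits of a proper action are closed submanifolds, so it suffices to show that each $T_z(Gz)$ is a complex subspace. Choose a basis $(X_a)$ of $\frg$ with $B(X_a,X_b)=\varepsilon_a\delta_{ab}$, $\varepsilon_a=\pm1$, whose first $d$ elements span $\frp_z$ and whose other elements span $\frk_z$. The Casimir tensor $\sum_a\varepsilon_aX_a\otimes X_a$ is dual to $B$, and so is fixed by every automorphism of $\frg$. Theorem~\ref{thm:vanishing} gives
\[
                 \sum_{a=1}^d\varepsilon_a\,X_a(z)\otimes X_a(z)=0.
\]
Consider the complex $n\times d$ matrix with columns $X_1(z),\dots,X_d(z)$. The last equation says that its rows span a totally isotropic subspace for the nondegenerate bilinear form $\sum\varepsilon_au_av_a$ on $\C^d$. Its rank is therefore at most $d/2$, and the complex span of its columns has real dimension at most $d$. The real span of the columns is $T_z(Gz)$, of dimension $d$. Thus the two spans coincide.
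\end{proof}

\section{Proof of Theorem~\ref{thm:split}}\label{sec:splitting}

\subsection{The stabilizers}

We use the following textbook facts about a connected semisimple Lie group $G$ \cite[Chapter~III, \S7; Chapter~VI, \S\S1--2; Chapter~VIII, \S\S4,~7]{Hel01}. All Cartan decompositions $\frg=\frk\oplus\frp$ are conjugate under $G$, and the Lie algebra of any compact subgroup lies in the summand $\frk$ of one of them. If the connected subgroup $K$ with Lie algebra $\frk$ is compact, then it is a maximal compact subgroup, and $X\mapsto\exp(X)K$ is a $K$-equivariant diffeomorphism $\frp\to G/K$. If, in addition, $G/K$ is given an invariant complex structure, then it is biholomorphic to a bounded symmetric domain.

By Proposition~\ref{prop:complex}, multiplication by $i$ on $T_z(Gz)$ defines a complex structure $J_z$ on $\frp_z$. It commutes with $\Ad(G_z)$ by~\eqref{eq:ad}. The next lemma is essentially due to Borel~\cite{Bor54}.

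\begin{lemma}\label{lem:stabilizer}
For every $z\in U$, the following statements hold.
\begin{enumerate}
\item The sum $\frg=\frk_z\oplus\frp_z$ is a Cartan decomposition, and $G_z$ is a connected maximal compact subgroup of $G$.
\item The only point of $Gz$ fixed by $G_z$ is $z$.
\item Only finitely many complex structures on $\frp_z$ commute with $\Ad(G_z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be the K\"ahler form of $\ke$. Its pullback under $g\mapsto gz$ is a closed left-invariant form on $G$. By Whitehead's lemma, $H^2(\frg;\R)=0$, so there is $Z\in\frg$ with
\[
      \omega_z\bigl(X(z),X'(z)\bigr)=B(Z,[X,X'])=B([Z,X],X')
      \qquad(X,X'\in\frg).
\]
The form $\omega_z$ is nondegenerate on the complex subspace $T_z(Gz)$. Comparing the kernels of the two sides shows that $\frk_z$ is the centralizer of $Z$. A maximal abelian subalgebra $\frt$ of $\frk_z$ thus contains $Z$ and is its own centralizer in $\frg$. As $G_z$ is compact, $\frt$ is a Cartan subalgebra of $\frg$ with purely imaginary roots.

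Accordingly, $\frg$ is the $B$-orthogonal sum of $\frt$ and real planes $\frm_\alpha$, one for each pair of roots $\pm\alpha$. These planes are pairwise nonisomorphic $\frt$-modules on which $\exp\frt$ acts by rotations, and $B$ is definite on each. The submodule $\frp_z$ is the sum of some of them. A complex structure on $\frp_z$ commuting with $\Ad(G_z)$ preserves each of these planes and acts on it by one of the two quarter turns. This proves~(3).

Suppose that $B$ is negative definite on some $\frm_\alpha\subset\frp_z$. Then $\frm_\alpha$ and the line $[\frm_\alpha,\frm_\alpha]\subset\frt$ span a copy of $\mathfrak{su}(2)$, which generates a compact subgroup of $G$. The orbit of $z$ under this subgroup has the $J_z$-invariant tangent plane $\frm_\alpha$. It is therefore a compact complex curve in $\C^n$, which is impossible. Hence $B$ is positive definite on $\frp_z$.

Choose a Cartan decomposition $\frk\oplus\frp$ with $\frk_z\subset\frk$. Since $B$ is negative definite on $\frk$, we have $\frk\cap\frp_z=0$, so $\frk=\frk_z$ and $\frp=\frp_z$. The identity component of $G_z$ is then maximal compact, and hence equals $G_z$. This proves~(1). Finally, $Gz$ is $G_z$-equivariantly diffeomorphic to $\frp_z$, in which $\exp\frt$ fixes only the origin. This proves~(2).
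\end{proof}

\subsection{The product decomposition}

Fix $o\in U$ and put
\[
      K=G_o,\qquad S=Go\cong G/K,\qquad Y=\{y\in U:ky=y\text{ for all }k\in K\}.
\]
By Proposition~\ref{prop:complex} and Lemma~\ref{lem:stabilizer}(1), $S$ is biholomorphic to a bounded symmetric domain, and all stabilizers are conjugate to $K$. The passage from a smooth to a holomorphic product in the next proof is as in~\cite[Proposition~5.5]{KLW26}.

\begin{proposition}\label{prop:product}
The set $Y$ is a connected complex submanifold of $U$, and
\[
             \Phi:S\times Y\longrightarrow U,\qquad\Phi(go,y)=gy,
\]
is a biholomorphism.
\end{proposition}

\begin{proof}
Every orbit meets $Y$, because all stabilizers are conjugate to $K$. For $y\in Y$, maximality of $K$ gives $G_y=K$, and Lemma~\ref{lem:stabilizer}(2) gives $Gy\cap Y=\{y\}$. Thus $\Phi$ is well defined and bijective.

By the slice theorem~\cite[Theorem~2.4.1]{DK00}, an invariant neighborhood of $Gy$ is equivariantly diffeomorphic to $G\times_KW$, where $W$ is a ball in an orthogonal representation of $K$. The stabilizer of a point of $W$ lies in $K$ and is maximal compact, so it equals $K$. The neighborhood is therefore $(G/K)\times W$, it meets $Y$ in $\{eK\}\times W$, and in these coordinates $\Phi$ is the identity. Hence $Y$ is a submanifold and $\Phi$ is a diffeomorphism. In particular, $Y$ is connected. It is complex because $T_yY$ is the space of $K$-fixed vectors in $T_yU$.

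For $y\in Y$ we have $\frp_y=\frp_o$. The complex structure $J_y$ on this space is continuous in $y$ and takes finitely many values by Lemma~\ref{lem:stabilizer}(3). So $J_y=J_o$ for all $y$. The $G$-equivariant map $\Phi(\cdot,y)$ thus has complex-linear differential at $o$, and hence everywhere. Each $\Phi(go,\cdot)=g|_Y$ is holomorphic as well. Therefore $d\Phi$ is complex-linear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
It remains to see that $\Aut(Y)$ is discrete. Identify $U$ with $S\times Y$ through $\Phi$. The homomorphism $\alpha\mapsto\id_S\times\alpha$ from $\Aut(Y)$ to $\Aut(U)$ is continuous. Elements of $G$ preserve the second coordinate, so the preimage of the open subgroup $G$ is $\{\id_Y\}$.
\end{proof}

\begin{remark}
The application to Bers--Griffiths domains $D\subset\C^2$ in~\cite[Theorem~3]{KLW26} no longer depends on the squeezing estimate proved there. Such a domain is bounded, contractible and pseudoconvex, and has a finite-volume quotient~\cite[Lemma~6.2 and Proposition~7.3]{Gri71}, so Theorem~\ref{thm:split} applies directly. The rest is as in~\cite{KLW26}. The factor $Y$ is not a curve, since a contractible Riemann surface has a nondiscrete automorphism group, and $D$ is not the ball~\cite[Theorem~1]{IN05}. Hence $D$ is the bidisk or $\Aut(D)$ is discrete.
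\end{remark}

\section{Totally real boundary points}\label{sec:boundary}

Let $\Omega\subset\C^m$, $m\ge1$, be a bounded convex domain. Write $(z,w)=\sum z_j\overline{w_j}$ and $\ip zw=\re(z,w)$. The support function of $\Omega$ and the normal cone at $p\in\overline\Omega$ are
\[
    h(\theta)=\max_{x\in\overline\Omega}\ip x\theta,
    \qquad
    N(p)=\{\theta\in\C^m:\ip p\theta=h(\theta)\}.
\]
We call a subset of a complex vector space \emph{totally real} if its real span $V$ satisfies $V\cap iV=\{0\}$.

\subsection{A Gaussian integral}

The following is a variant of~\cite[Proposition~6.1]{KLW26}. As in that paper, the conclusion is read off from the derivative of the nearest-point projection.

\begin{proposition}\label{prop:point}
There are $p\in\partial\Omega$ and $q\in N(p)$ such that both $N(p)$ and
\[
            \cF=\{x-p:x\in\overline\Omega,\ \ip{x-p}q=0\}
\]
are totally real.
\end{proposition}

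\begin{proof}
Translate so that $0\in\Omega$. Let $P:\C^m\to\overline\Omega$ be the nearest-point projection, and put $Q(y)=y-P(y)$. The map $P$ is $1$-Lipschitz, and $P(y)$ is the unique $p\in\overline\Omega$ with $y-p\in N(p)$. On $\C^m\times\C^m$, the holomorphic form of top degree
\[
   \eta=e^{-\sum z_j\zeta_j}\,dz_1\wedge\dots\wedge dz_m\wedge d\zeta_1\wedge\dots\wedge d\zeta_m
\]
is closed. We pull it back by the maps
\[
   \Psi_t(y)=\bigl(P(y)+tQ(y),\ \overline{Q(y)+tP(y)}\bigr),
   \qquad y\in\C^m,\quad 0\le t\le1.
\]
Since $\ip PQ=h(Q)\ge0$, along these maps we have
\[
   \re\sum z_j\zeta_j=(1+t^2)\ip PQ+t\bigl(|P|^2+|Q|^2\bigr)\ge h(Q)\ge c|y|-C,
\]
with constants $c,C>0$ depending only on $\Omega$. On $[0,1]\times\{|y|\le T\}$, the homotopy has Lipschitz constant $O(1+T)$. Apply Stokes' theorem on this cylinder; it holds for pullbacks of smooth forms by Lipschitz maps~\cite[\S4.1]{Fed69}. The lateral boundary term decays exponentially as $T\to\infty$. Since $\Psi_1(y)=(y,\overline y)$, we obtain
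\[
   \int_{\C^m}\Psi_0^*\eta
     =\int_{\C^m}e^{-|y|^2}\,dy_1\wedge\dots\wedge dy_m\wedge d\overline y_1\wedge\dots\wedge d\overline y_m\ne0.
\]

Hence there is a point $y$ at which $P$ has a real derivative $A$ and $\Psi_0^*\eta\ne0$. The map
\[
                   u\longmapsto\bigl(Au,\ \overline{u-Au}\bigr)
\]
then sends a real basis of $\C^m$ to a complex basis of $\C^{2m}$, so its image is totally real. This image contains $\{0\}\times\overline{\ker A}$ and $\ker(I-A)\times\{0\}$. Thus $\ker A$ and $\ker(I-A)$ are totally real.

Put $p=P(y)$ and $q=Q(y)$. For $\theta\in N(p)$, $u\in\cF$ and $0\le s\le1$, we have $q+s\theta\in N(p)$ and $q\in N(p+su)$. In other words,
\[
                 P(y+s\theta)=p,\qquad P(y+su)=p+su.
\]
Differentiating at $s=0$ gives $N(p)\subset\ker A$ and $\cF\subset\ker(I-A)$. Finally, $q\ne0$, since otherwise $\cF=\overline\Omega-p$ would span $\C^m$. Hence $p\in\partial\Omega$.
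\end{proof}

\subsection{Orbit limits}

The next lemma will be applied to an orbit.

\begin{lemma}\label{lem:limit}
Let $O\subset\Omega$ be a set such that $\sup_O|f|=\sup_\Omega|f|$ for every entire function $f$. Then the point $p$ of Proposition~\ref{prop:point} lies in $\overline O$.
\end{lemma}

\begin{proof}
An orthonormal basis of the real span of $\cF$ is linearly independent over $\C$. Extend it to a complex basis of $\C^m$, and let $b$ be the sum of the squares of the coordinates in that basis. Then $b$ is a holomorphic polynomial with $b(u)=|u|^2$ for $u\in\cF$. The entire functions
\[
                f_j(z)=\exp\bigl(j\,(z-p,q)-b(z-p)\bigr),\qquad j\ge1,
\]
equal $1$ at $p$. By hypothesis, there are points $z_j\in\overline O$ with $|f_j(z_j)|\ge1$. Since $q\in N(p)$, this gives
\[
                  \re b(z_j-p)\le j\ip{z_j-p}q\le0.
\]
The left-hand side is bounded. Any accumulation point $x\in\overline O$ of $(z_j)$ therefore satisfies $x-p\in\cF$ and $|x-p|^2=\re b(x-p)\le0$. Thus $x=p$.
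\end{proof}

\section{One-parameter groups and Theorem~\ref{thm:convex}}\label{sec:flows}

\subsection{Rescaled translations}

Keep the notation of Section~\ref{sec:boundary}. For $z\in\C^m$ and $|\theta|=1$, put
\[
        s_\theta(z)=h(\theta)-\ip z\theta,\qquad
        \delta(z)=\min_{|\theta|=1}s_\theta(z).
\]
Then $\Omega=\{\delta>0\}$, and on $\Omega$ the function $\delta$ is the distance to the boundary. Let $d_\Omega$ be the Kobayashi distance, normalized so that the right half-plane $\mathbb H$ has the metric $|dw|/(2\re w)$. Comparison with balls shows that $d_\Omega$ dominates a multiple of the Euclidean distance, and that a vector $\xi$ at $z$ has Kobayashi length at most $|\xi|/\delta(z)$. Since $s_\theta$ is the real part of a holomorphic map $\Omega\to\mathbb H$, the Schwarz--Pick lemma gives
\begin{equation}\label{eq:harnack}
            s_\theta(y)\ge e^{-2d_\Omega(x,y)}s_\theta(x)\qquad(x,y\in\Omega).
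\end{equation}
In particular, closed $d_\Omega$-balls are compact.

The next statement is essentially \cite[Proposition~7.2]{KLW26}. We use the same translations, but take the limit of the flows directly, without passing through vector fields.

\begin{proposition}\label{prop:flow}
Let $o\in\Omega$ and $\gamma_j\in\Aut(\Omega)$. If $p_j=\gamma_j(o)$ converges to a point $p\in\partial\Omega$ for which $N(p)$ is totally real, then $\Aut(\Omega)$ contains a nontrivial one-parameter subgroup.
\end{proposition}

\begin{proof}
Write $\delta_j=\delta(p_j)=s_{\nu_j}(p_j)$ with $|\nu_j|=1$. Then $\delta_j\to0$, and after passing to a subsequence, $\nu_j$ converges to a unit vector $\nu\in N(p)$. By total reality, $i\nu$ is not in the real span of $N(p)$. Choose a unit vector $v$ that is $\ip\cdot\cdot$-orthogonal to $N(p)$ but not to $i\nu$. Then $(v,\nu)$ is purely imaginary and nonzero. We claim that
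\begin{equation}\label{eq:small}
    \varepsilon_j:=\max_{|\theta|=1}\frac{\delta_j\,|\ip v\theta|}{s_\theta(p_j)}\longrightarrow0.
\end{equation}
If not, then along a subsequence $\varepsilon_j\ge\varepsilon>0$, and maximizers $\theta_j$ converge to some $\theta$. From $s_{\theta_j}(p_j)\le\delta_j/\varepsilon$ we get $\theta\in N(p)$. From $\delta_j\le s_{\theta_j}(p_j)$ we get $|\ip v\theta|\ge\varepsilon$. This contradicts the choice of $v$.

Now consider the maps
\[
          \varphi_j^t(z)=\gamma_j^{-1}\bigl(\gamma_j(z)+t\delta_jv\bigr),\qquad t\in\R.
\]
Let $L\subset\Omega$ be compact, let $T>0$, and put $c=\min_{z\in L}e^{-2d_\Omega(o,z)}$. By~\eqref{eq:harnack}, \eqref{eq:small} and the invariance of $d_\Omega$, for all large $j$ we have
\[
    s_\theta\bigl(\gamma_j(z)+t\delta_jv\bigr)\ge(c-T\varepsilon_j)\,s_\theta(p_j)\ge\frac{c\,\delta_j}2
    \qquad(z\in L,\ |t|\le T,\ |\theta|=1).
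\]
Thus $\varphi_j^t(z)$ is defined for these $z$ and $t$, and integration along the segment gives
\[
    d_\Omega\bigl(\varphi_j^t(z),\varphi_j^{t'}(z)\bigr)\le\frac2c\,|t-t'|
    \qquad(z\in L,\ |t|,|t'|\le T).
\]
As $\varphi_j^0=\id$, these points stay in a compact subset of $\Omega$ independent of $j$. The maps are equicontinuous in $t$ by the same inequality, and in $z$ by Cauchy's estimates. A subsequence therefore converges locally uniformly on $\R\times\Omega$ to a continuous family of holomorphic maps $\varphi^t:\Omega\to\Omega$. The identities $\varphi_j^0=\id$ and $\varphi_j^t\circ\varphi_j^{t'}=\varphi_j^{t+t'}$ pass to the limit, so $(\varphi^t)$ is a one-parameter subgroup of $\Aut(\Omega)$.

It remains to see that this subgroup is nontrivial. The function $z\mapsto1-(z-p_j,\nu_j)/\delta_j$ has real part $s_{\nu_j}(z)/\delta_j$, so it maps $\Omega$ into $\mathbb H$. Hence
\[
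    d_\Omega\bigl(o,\varphi^1(o)\bigr)=\lim_jd_\Omega(p_j,p_j+\delta_jv)
       \ge d_{\mathbb H}\bigl(1,1-(v,\nu)\bigr)>0.\qedhere
\]
\end{proof}

\subsection{The complementary factor}

We return to the biholomorphism $\Phi:S\times Y\to U$ of Proposition~\ref{prop:product}. Let $\pr_S$ and $\pr_Y$ be the components of $\Phi^{-1}$, so that $Y=\pr_S^{-1}(o)$. The following lemma is due to Frankel~\cite[Corollary~5.5]{Fra89}; see also~\cite[Lemma~7.7]{KLW26}.

\begin{lemma}\label{lem:factor}
If $U$ is convex, then $Y$ is a bounded convex domain in a complex affine subspace of $\C^n$.
\end{lemma}

\begin{proof}
Fix $a\in Y$ and $t\in[0,1]$. By convexity of $U$, the formula
\[
      \Theta(s,y)=\Bigl(\pr_S\bigl((1-t)\Phi(s,a)+t\,\Phi(s,y)\bigr),\ y\Bigr)
\]
defines a holomorphic self-map of $S\times Y\cong U$. It fixes $S\times\{a\}$ pointwise and preserves the second coordinate. Its derivative at $(o,a)$ is therefore $I+E$ with $E^2=0$. The derivatives $I+jE$ of its iterates are bounded by Cauchy's estimates, so $E=0$. By Cartan's uniqueness theorem, a holomorphic self-map of a bounded domain with derivative $I$ at a fixed point is the identity. Thus $\Theta=\id$, and taking $s=o$ gives $(1-t)a+ty\in Y$ for all $y\in Y$.

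So $Y$ is convex. It is then contained in the complex affine space $a+T_aY$, and it is open in that space because the dimensions agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Convex domains are pseudoconvex, so Section~\ref{sec:splitting} gives $U\cong S\times Y$ with $\Aut(Y)$ discrete. Suppose that $m=\dim_\C Y\ge1$. By Lemma~\ref{lem:factor}, we may regard $Y$ as a bounded convex domain in $\C^m$.

Each $\gamma\in\Gamma$ normalizes $G$, and so permutes the $G$-orbits, which are the fibers of $\pr_Y$. Hence $\overline\gamma=\pr_Y\circ\gamma|_Y$ is an automorphism of $Y$, with inverse $\overline{\gamma^{-1}}$. Put $O=\{\overline\gamma(o):\gamma\in\Gamma\}$. For an entire function $f$ on $\C^m$, Lemma~\ref{lem:orbit} applied to $f\circ\pr_Y$ gives $\sup_O|f|=\sup_Y|f|$. By Proposition~\ref{prop:point} and Lemma~\ref{lem:limit}, the orbit $O$ accumulates at a boundary point of $Y$ whose normal cone is totally real. Proposition~\ref{prop:flow} now contradicts the discreteness of $\Aut(Y)$. Therefore $m=0$, and $U$ is biholomorphic to the bounded symmetric domain $S$.
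\end{proof}

\begin{thebibliography}{BLPS99}

\bibitem[BLPS99]{BLPS99}
I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. \textbf{9} (1999), 29--66.

\bibitem[BA82]{BA82}
B.~Berndtsson and M.~Andersson, \emph{Henkin--Ramirez formulas with weight factors}, Ann. Inst. Fourier \textbf{32} (1982), no.~3, 91--110.

\bibitem[Bor54]{Bor54}
A.~Borel, \emph{K\"ahlerian coset spaces of semisimple Lie groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{40} (1954), 1147--1151.

\bibitem[CY80]{CY80}
S.-Y.~Cheng and S.-T.~Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem[DK00]{DK00}
J.~J.~Duistermaat and J.~A.~C.~Kolk, \emph{Lie groups}, Springer, 2000.

\bibitem[Fed69]{Fed69}
H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

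\bibitem[Fra89]{Fra89}
S.~Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. \textbf{163} (1989), 109--149.

\bibitem[Fra95]{Fra95}
S.~Frankel, \emph{Locally symmetric and rigid factors for complex manifolds via harmonic maps}, Ann. of Math. \textbf{141} (1995), 285--300.

\bibitem[Gar47]{Gar47}
L.~G\aa rding, \emph{Note on continuous representations of Lie groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{33} (1947), 331--332.

\bibitem[Gri71]{Gri71}
P.~A.~Griffiths, \emph{Complex-analytic properties of certain Zariski open sets on algebraic varieties}, Ann. of Math. \textbf{94} (1971), 21--51.

\bibitem[Gri09]{Gri09}
A.~Grigor'yan, \emph{Heat kernel and analysis on manifolds}, Amer. Math. Soc. and International Press, 2009.

\bibitem[Hel01]{Hel01}
S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Amer. Math. Soc., 2001.

\bibitem[IN05]{IN05}
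Y.~Imayoshi and M.~Nishimura, \emph{A remark on universal coverings of holomorphic families of Riemann surfaces}, Kodai Math. J. \textbf{28} (2005), 230--247.

\bibitem[Kob80]{Kob80}
S.~Kobayashi, \emph{The first Chern class and holomorphic tensor fields}, Nagoya Math. J. \textbf{77} (1980), 5--11.

\bibitem[Kob98]{Kob98}
S.~Kobayashi, \emph{Hyperbolic complex spaces}, Springer, 1998.

\bibitem[KLW26]{KLW26}
L.~Kuai, K.~Liu and Y.~Wu, \emph{Rigidity of complex bounded domains with finite-volume quotients}, arXiv:1801.00459, revised version, 2026 (first version 2018).

\bibitem[MY83]{MY83}
N.~Mok and S.-T.~Yau, \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. \textbf{39}, Part~1, Amer. Math. Soc., 1983, 41--59.

\bibitem[Nad90]{Nad90}
A.~M.~Nadel, \emph{Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle}, Ann. of Math. \textbf{132} (1990), 193--211.

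\bibitem[PW26a]{PW26a}
X.~Pu and L.~Wang, \emph{Geometry of bounded domains with piecewise smooth boundary}, arXiv:2604.27337.

\bibitem[PW26b]{PW26b}
X.~Pu and L.~Wang, \emph{Finite volume quotients of bounded domains with piecewise smooth boundary}, arXiv:2610.19807.

\bibitem[Siu91]{Siu91}
Y.-T.~Siu, \emph{Uniformization in several complex variables}, in: Contemporary geometry, Plenum, 1991, 95--130.

\bibitem[Yau78]{Yau78}
S.-T.~Yau, \emph{On the heat kernel of a complete Riemannian manifold}, J. Math. Pures Appl. \textbf{57} (1978), 191--201.

\bibitem[Yeu09]{Yeu09}
S.-K.~Yeung, \emph{Geometry of domains with the uniform squeezing property}, Adv. Math. \textbf{221} (2009), 547--569.

\bibitem[Zim21]{Zim21}
A.~Zimmer, \emph{Smoothly bounded domains covering finite volume manifolds}, J. Differential Geom. \textbf{119} (2021), 161--182.

\end{thebibliography}

\end{document}
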